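\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bM}{\mathbf M}
\newcommand{\bP}{\mathbf P}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\tG}{\widetilde{\mathbf G}}
\newcommand{\tM}{\widetilde{\mathbf M}}
\newcommand{\tP}{\widetilde{\mathbf P}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Zst}{\mathfrak Z^{\rm st}}
\newcommand{\A}{\mathbb A}
\newcommand{\un}{\underline}
\newcommand{\Res}{{\rm Res}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\GU}{{\rm GU}}
\newcommand{\Dell}{D_{\rm ell}}

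\title[The base change fundamental lemma for ramified extensions]{The base change fundamental lemma for parahoric Hecke algebras and ramified extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/F$ be any cyclic extension of $p$-adic fields and $G$ any connected reductive $F$-group. We prove that, on functions bi-invariant under a parahoric subgroup of $G(E)$, the base change transfer of twisted orbital integrals commutes with the stable Bernstein center. In particular, the transfer of a central element of a parahoric Hecke algebra is obtained from the transfer of the unit by applying the base change homomorphism. This removes both unramifiedness hypotheses, on $G$ and on $E/F$, from the fundamental lemma of Haines. When $E/F$ is ramified the transfer is in general no longer of parahoric level, and it can have supercuspidal components.
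\end{abstract}

\maketitle

\section{Introduction}

Throughout this paper $E/F$ is a cyclic extension of $p$-adic fields, $r$ is its degree, and $\theta$ generates its Galois group. The extension may be ramified, even wildly. We fix an arbitrary connected reductive $F$-group $G$, with quasi-split inner form $G^*$. If $J\subset G(E)$ is a compact open subgroup, then $\cH_J(G(E))$ is the algebra of compactly supported $J$-bi-invariant functions, $e_J$ is its unit, and $Z(\cH_J(G(E)))$ is its center.

For $\delta\in G(E)$, the geometric conjugacy class of $\delta\theta(\delta)\cdots\theta^{r-1}(\delta)$ is defined over $F$. When it is strongly regular it determines a stable conjugacy class $\cN\delta$ in $G^*(F)$, see \cite{Ko82}. Given a strongly regular stable class $a$ in $G^*(F)$ and functions $f\in C_c^\infty(G^*(F))$, $\phi\in C_c^\infty(G(E))$, put
\begin{align*}
\SO_a(f)&=\sum_{\gamma}\int_{G^*_\gamma(F)\backslash G^*(F)}f(g^{-1}\gamma g)\,d\bar g,\\
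\SO_a(\phi)&=\sum_{\delta}\int_{G_{\delta\theta}(F)\backslash G(E)}\phi(g^{-1}\delta\theta(g))\,d\bar g .
\end{align*}
The first sum is over the conjugacy classes in $a$. The second, which may be empty, is over the $\theta$-conjugacy classes with $\cN\delta=a$. All the centralizers are canonically isomorphic to one torus $T_a$, and carry the same measure.

\begin{defn}\label{assoc}
We say that $\phi$ and $f$ are \emph{associated} if $\SO_a(\phi)=\SO_a(f)$ for every strongly regular $a$.
\end{defn}

Every $\phi$ has an associated $f$, and the matching then extends to all semi-simple elements, with the usual signs; see \cite[Prop.~7.2]{Cl} and \cite[\S3]{Lab99}. A fundamental lemma should say what $f$ is. For spherical Hecke algebras this was done by Kottwitz \cite{Ko86b}, Clozel \cite{Cl} and Labesse \cite{Lab90}. Our starting point is the following generalization \cite{H09}.

\begin{theorem}[Haines]\label{haines}
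Assume that $G$ and $E/F$ are unramified, and that the parahoric subgroup $J\subset G(E)$ comes from a parahoric subgroup $J_F\subset G(F)$. Then each $\phi\in Z(\cH_J(G(E)))$ is associated with its image in $Z(\cH_{J_F}(G(F)))$ under the base change homomorphism.
\end{theorem}

For ramified $E/F$ no statement of this shape is possible. Take $p$ odd, $G={\rm SL}_2$, $E/F$ ramified quadratic, and $J={\rm SL}_2(\mathcal O_E)$. Let $\pi$ be a supercuspidal representation of $\GL_2(F)$ whose parameter has as projective image the Galois group of the biquadratic extension of $F$. The base change of $\pi$ restricts to an unramified principal series of ${\rm SL}_2(E)$, which has a line of $J$-fixed vectors. By the Shintani character identity \cite{AC}, every function associated with $e_J$ has non-zero trace on $\pi|_{{\rm SL}_2(F)}$. So the base change homomorphism has to act on supercuspidal components as well.

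Such a homomorphism is provided by the stable Bernstein center. Let $\Zst(G)=\Zst(G^*)$ be the ring of regular functions on the variety of semi-simple Langlands parameters $\lambda:W_F\to{}^LG$. Through the correspondence of Fargues and Scholze \cite{FS} it acts on $C_c^\infty(G^*(F))$. Writing $\lambda|_E$ for the restriction of $\lambda$ to $W_E$, we define
$$
b:\Zst(G_E)\longrightarrow\Zst(G^*),\qquad b(z)(\lambda)=z(\lambda|_E).
$$
Here is our main result. It has no hypothesis on $G$, on $E/F$ or on $p$.

\begin{theorem}\label{main}
Let $J$ be any parahoric subgroup of $G(E)$ and let $\phi\in\cH_J(G(E))$. If $\phi$ and $f$ are associated, then $z*\phi$ and $b(z)*f$ are associated for every $z\in\Zst(G_E)$.
\end{theorem}

\begin{cor}\label{center}
Let $u_J$ be associated with $e_J$. Every $\phi\in Z(\cH_J(G(E)))$ has the form $z*e_J$ with $z\in\Zst(G_E)$, and $\phi$ is then associated with $b\phi:=b(z)*u_J$.
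\end{cor}

In the situation of Theorem \ref{haines} one may take $u_J=e_{J_F}$ by \cite{Ko86b}, and one recovers that theorem. We can also write down $u_J$ in the following ramified case. Let $G$ be quasi-split, and let $T$ be the centralizer of a maximal $F$-split torus. Let $I^+\subset G(F)$ be a pro-$p$ Iwahori subgroup and $I_E\subset G(E)$ a $\theta$-stable Iwahori subgroup, both attached to alcoves in the apartments of $T$. Let $T_N\subset T(F)$ be the image of $T(E)\cap I_E$ under the norm.

\begin{cor}\label{explicit}
If $G$ is quasi-split and $E/F$ is tamely ramified, then $z*e_{I_E}$ and $b(z)*e_{T_NI^+}$ are associated for all $z\in\Zst(G_E)$.
\end{cor}

For instance, if $G$ is split and $E/F$ is totally and tamely ramified, then $T_NI^+$ consists of the elements of the Iwahori subgroup whose image in the finite torus is an $r$-th power.

\medskip

We prove a dual form of Theorem \ref{main}, about the twisted characters obtained by lifting stable characters, by induction on the semi-simple rank. The first part of the proof is local. We show that in a minimal counterexample the offending part of the lifted character is killed by all proper Jacquet functors. Aubert duality then forces it to come from an elliptic element in the twisted $R$-group of a unitary principal series; this step plays the role of Clozel's temperedness argument in \cite{Cl,H09}. Such elements do exist, as the example above shows, but a look at a dual alcove confines them to inner forms of $\GL_n$ and to two unitary groups of relative rank one. The second part treats these groups, by a simple trace formula in the manner of \cite{Cl,Lab99} and, in one case, by a parity argument. The induction through elliptic stable characters goes back to Arthur \cite{Ar}, and was applied to the Bernstein center by Varma \cite{Va} and Hansen \cite{Han}.

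\medskip

Theorem \ref{haines} has been extended to principal series blocks by Haines \cite{H12} and Li \cite{Li}, and to local function fields by Feng \cite{Fe20}, Bartling--Ito \cite{BI} and Jiang \cite{Ji}. All of these works take $E/F$ unramified. For ramified extensions, the case of $\GL_n$ follows from Arthur--Clozel \cite{AC}. The behavior of Fargues--Scholze parameters under base change of prime degree $\ell\ne p$ has been studied modulo $\ell$ by Feng \cite{Fe24}, and for large $\ell$ and tame supercuspidal representations by Cotner--Feng \cite{CF}.

One expects Theorem \ref{main} to hold for every $\phi\in C_c^\infty(G(E))$; for unramified $E/F$ this is a form of \cite[Conj.~6.2.3]{H14}. We do not prove this. At deeper level our descent leaves elliptic characters of arbitrary groups, for which the local-global compatibility needed in the second part is not available. Nor do we give a closed formula for $u_J$ beyond the two cases above.

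Besides classical results, we rely on \cite{FS}, on Hansen's stability theorem \cite{Han}, and on the spectral transfer of M\oe glin--Waldspurger \cite{MW16}. For unitary groups we use Mok's classification \cite{Mok}, completed in \cite{AGIKMS,HD}, and its comparison with \cite{FS} in \cite{DHKZ}.

\medskip

The paper is organized as follows. Section \ref{prelim} introduces a class of twisted spaces suited to the induction and collects facts about characters. Section \ref{bchom} reduces Theorem \ref{main} and Corollary \ref{center} to a spectral statement. Section \ref{descent} contains the descent, the proof of Corollary \ref{explicit}, and the classification. Section \ref{reductions} reduces to general linear and unitary similitude groups, and section \ref{global} gives the global argument. The proof is concluded in section \ref{final}.

\section{Base change spaces and other preliminaries}\label{prelim}

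\subsection{Base change spaces}

A $\theta$-stable class of Levi subgroups of $G_E$ need not come from $G$. So the induction requires slightly more than the cosets $G(E)\theta$.

Let $H$ be a quasi-split connected reductive $F$-group. Let $Z$ be its center, $A$ the maximal split torus in $Z$, and $\fc$ the variety of semi-simple conjugacy classes of $H$. Put $\bH=\Res_{E/F}H_E$ and embed $H$ in it diagonally. Since $Z$ is central in $\bH\rtimes{\rm Gal}(E/F)$, the quotient $\bH/Z$ acts on this group by conjugation. Twisting by a Galois $1$-cocycle $\xi$ with values in $\bH/Z$ gives a disconnected $F$-group. Let $\bG$ be its neutral component and $\tG$ the component corresponding to $\bH\theta$.

\begin{defn}
If $\tG(F)\neq\emptyset$, we call $\tG$ a \emph{base change space} for $H$.
\end{defn}

The group $\bG$ is the restriction of scalars of an inner form of $H_E$. If $H=G^*$ and $\xi$ is a cocycle in $H/Z$ defining $G$, then $\tG(F)=G(E)\theta$. We call this the space \emph{attached to $G$}, and we regard functions on $G(E)$ as functions on it.

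Over $\overline F$ we have $\bH=H^r$. For $\delta\in\bH\theta$ the components of $\delta^r\in H^r$ are conjugate, and we let $\cN\delta\in\fc$ be their common image. This morphism is defined over $F$ and invariant under conjugation, so it gives $\cN:\tG\to\fc$. A strongly regular point $a\in\fc(F)$ is the same thing as a strongly regular stable class in $H(F)$, by \cite{Ko82}. The fiber $\cN^{-1}(a)$ is then a homogeneous space under $\bG$ with stabilizer $T_a$. We call $a$, and the elements above it, \emph{elliptic} if $T_a/A$ is anisotropic. Definition \ref{assoc} applies verbatim to functions on $\tG(F)$ and $H(F)$.

\subsection{Levi subspaces}

Call a standard parabolic subgroup $P=MU$ of $H$ \emph{relevant} if $\bG$ has a parabolic $F$-subgroup $\bP$ of the type of $\Res_{E/F}P_E$. In that case choose a Levi factor $\bM$ of $\bP$, and let $\tP$ and $\tM$ be the normalizers in $\tG$ of $\bP$ and of $(\bP,\bM)$. Pairs of a given type are conjugate under $\bG(F)$, so $\tM(F)\ne\emptyset$. After changing $\xi$ by a coboundary, $(\bP,\bM)$ is the standard pair and $\xi$ takes values in $(\Res_{E/F}M_E)/Z$. Hence $\tM$ is a base change space for $M$. Up to conjugacy, these are all the parabolic and Levi subspaces of $\tG$.

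\subsection{A parity condition}

Write $H_{\rm ad}=\prod_i\Res_{F_i/F}H_i$ with $H_i$ absolutely simple. Let $\bG_{\rm ad}=\prod_i\bG_i$ be the corresponding decomposition, and put $E_i=EF_i$. We call $\tG$ \emph{admissible} if $\bG_i$ is quasi-split whenever $[E_i:F_i]$ is even and $H_i$ is of outer type over $E_i$.

\begin{lemma}\label{parity}
The space attached to $G$ is admissible. Levi subspaces of admissible spaces are admissible.
\end{lemma}

\begin{proof}
The group $H^1(F_i,H_i)$ is the group of Galois coinvariants of $\pi_1(H_i)$ \cite{Ko86a}. Suppose that $H_i$ is of outer type over $E_i$. If it is a triality form over $F_i$, then $H^1(F_i,H_i)$ is trivial. Otherwise the Galois groups of $F_i$ and $E_i$ act on $\pi_1(H_i)$ through the same group of order $2$. The coinvariants then have order at most $2$, and restriction to $E_i$ is multiplication by $[E_i:F_i]$. This proves the first assertion.

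A simple factor $\Res_{F'/F}H'$ of $M_{\rm ad}$ arises from some $H_i$, with $F'\supset F_i$. If $H'$ is of outer type over $EF'$, then so is $H_i$ over $E_i$. Also $[EF':F']$ divides $[E_i:F_i]$. Since Levi subgroups of quasi-split groups are quasi-split, the second assertion follows.
\end{proof}

\subsection{Twisted characters}

An irreducible representation $\Pi$ of $\bG(F)$ whose class is fixed by $\tG(F)$ extends to $\tG(F)$, uniquely up to a scalar. The characters of these extensions are linearly independent, and we view them both as distributions and as functions on the strongly regular set. A \emph{virtual character} is a finite complex linear combination of them. Its \emph{constituents} are the $\Pi$ that occur. We use the following facts from \cite[\S\S2, 3, 7]{MW18}, together with the Langlands classification. The case $E=F$ is included.

\smallskip

(E1) An \emph{elliptic triple} $(\bM,\sigma,w)$ consists of a Levi subgroup $\bM$ of $\bG$, a discrete series representation $\sigma$ of $\bM(F)$, and a class $w$ modulo $\bM(F)$ in the normalizer of $\bM$ in $\tG(F)$. One requires that $w\sigma\cong\sigma$, that $w$ has no non-zero fixed vector in $\mathfrak a_{\bM}^{\bG}$, and that no rank one Plancherel factor $\mu_\alpha$ vanishes at $\sigma$. A triple defines a virtual character whose constituents occur in the representation induced from $\sigma$. These characters span the space $\Dell(\tG)$ of \emph{elliptic tempered} virtual characters. In particular, $\Dell(\tG)$ is the direct sum of its parts with a given cuspidal support.

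\smallskip

(E2) For virtual characters on which $A(F)$ acts by unitary characters, let $\langle\Xi,\Xi'\rangle$ be the elliptic inner product. It is the integral of $\Xi\,\overline{\Xi'}$, times the Weyl discriminant, over the elliptic classes modulo $A(F)$, distinct characters of $A(F)$ being orthogonal. It is positive definite on $\Dell(\tG)$. Virtual characters whose constituents have no cuspidal support in common are orthogonal.

\smallskip

(E3) Let $\Xi\in\Dell(\tG)$ transform by a character of $A(F)$. Then $\Xi$ has a \emph{pseudo-coefficient} $\phi_\Xi\in C_c^\infty(\tG(F))$. Its non-elliptic strongly regular orbital integrals vanish, and $\Xi'(\phi_\Xi)=\langle\Xi',\Xi\rangle$ if $\Xi'$ transforms by the same character of $A(F)$. Moreover $\Xi'(\phi_\Xi)=0$ if $\Xi'$ is orthogonal to all the twists $(\eta\circ\cN)\Xi$, where $\eta$ is a unitary unramified character of $H(F)$.

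\subsection{Stable characters and their lifts}

A virtual character $\Theta$ of $H(F)$ is \emph{stable} if, on the strongly regular set, it is a function on $\fc(F)$. Its \emph{lift} is the function $\Theta^E=\Theta\circ\cN$ on $\tG(F)$. The Weyl integration formula gives
\begin{equation}\label{weyl}
\Theta^E(\phi)=\Theta(f)\qquad\text{if $\phi$ and $f$ are associated.}
\end{equation}
In the language of \cite{MW16}, $H$ is the principal elliptic endoscopic group of $\tG$, the correspondence of classes is $\cN$, and the transfer factor is constant. We use three known results.

\smallskip

(S1) Every $\phi\in C_c^\infty(\tG(F))$ has an associated $f$ \cite[I.2]{MW16}. A function on $H(F)$ killed by all stable virtual characters has vanishing stable orbital integrals \cite{Ar}.

\smallskip

(S2) Every stable virtual character is a sum of characters $i_P(\Theta_M)$, where $\Theta_M$ is an unramified twist of a stable element of $\Dell(M)$; see \cite[Thm.~6.1]{Ar} and \cite[XI.3]{MW16}.

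\smallskip

(S3) If $\Theta\in\Dell(H)$ is stable, then $\Theta^E\in\Dell(\tG)$ \cite[XI.4]{MW16}.

\smallskip

Here and below $i_P$ and $r_P$ denote normalized induction and the normalized Jacquet functor. Lemma \ref{desc} will show that every lift $\Theta^E$ is a virtual character.

\section{The base change homomorphism}\label{bchom}

\subsection{Parameters}

Fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. Fargues and Scholze attach a semi-simple parameter $\lambda_\pi$ to each irreducible representation $\pi$ of $H(F)$. They construct a homomorphism from $\Zst(H)$ to the Bernstein center, under which $z$ acts on $\pi$ by $z(\lambda_\pi)$. By \cite[Thm.~I.9.6]{FS}, the map $\pi\mapsto\lambda_\pi$ is the usual one for tori. It is compatible with twisting, central characters, products, restriction of scalars, normalized parabolic induction, and pull-back along homomorphisms which are isomorphisms on adjoint groups. In particular, $\lambda_\pi$ depends only on the cuspidal support of $\pi$. The same applies to $\bG$, whose parameters we regard as parameters of $W_E$ in $^LH$.

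A virtual character \emph{has parameter} $\lambda$ if all its constituents do. Hansen \cite[Thm.~1.1]{Han} proves that $\Zst(H)$ preserves the functions with vanishing stable orbital integrals. Equivalently:

\smallskip

(S4) The part of a stable virtual character which has a given parameter is stable.

\subsection{A spectral form of the theorem}

Call an irreducible representation $\Pi$ of $\bG(F)$ \emph{almost unramified} if its pull-back to $\bG_{\rm sc}(F)$ has a non-zero Iwahori-fixed vector. By the theorem of Borel and Casselman, this means that its cuspidal support is $(\bM_0,\chi)$, where $\bM_0$ is a minimal Levi subgroup and $\chi$ is a character whose pull-back $\chi_{\rm sc}$ to the preimage of $\bM_0$ in $\bG_{\rm sc}$ is unramified. If such a $\Pi$ is a subquotient of $i_{\bP}(\Pi')$ with $\Pi'$ irreducible, then $\Pi'$ is almost unramified as well. Consider the following property of $\tG$.

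\smallskip

\noindent(BC) \emph{If $\Theta$ is a stable virtual character of $H(F)$ with parameter $\lambda$, then every almost unramified constituent of $\Theta^E$ has parameter $\lambda|_E$.}

\begin{theorem}\label{spectral}
Every admissible base change space satisfies {\rm (BC)}.
\end{theorem}

\begin{proof}[Proof that Theorem \ref{spectral} implies Theorem \ref{main}]
By Lemma \ref{parity}, (BC) holds for the space attached to $G$. Let $f'$ be associated with $z*\phi$, and let $\Theta$ be stable with parameter $\lambda$. A constituent of $\Theta^E$ without $J$-fixed vectors kills both $\phi$ and $z*\phi$. The other constituents are almost unramified. Therefore, by (\ref{weyl}),
$$
\Theta(f')=\Theta^E(z*\phi)=z(\lambda|_E)\,\Theta^E(\phi)=b(z)(\lambda)\,\Theta(f)=\Theta(b(z)*f).
$$
By (S4) and (S1), the functions $f'$ and $b(z)*f$ have the same stable orbital integrals.
\end{proof}

\subsection{Proof of Corollary \ref{center}}

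We must show that $z\mapsto z*e_J$ maps $\Zst(G_E)$ onto $Z(\cH_J(G(E)))$. This center is the ring of functions on the variety of cuspidal supports of representations with $J$-fixed vectors \cite[\S11]{H14}. By \cite[\S1]{H15}, the Satake parameter is a closed immersion of that variety into the variety of parameters of $W_E$ whose cocycle is trivial on inertia. The latter is a union of connected components of the variety of all semi-simple parameters.

It remains to see that the Satake parameter is the Fargues--Scholze parameter. Compatibility with induction and twisting reduces this to the trivial representation of a minimal Levi subgroup. The adjoint group of that subgroup is a product of groups ${\rm PGL}_1(B)$, with $B$ a division algebra, and for these we apply \cite[Thm.~1.0.3]{HKW}. \qed

\section{Descent}\label{descent}

\subsection{Descent formulas}

\begin{lemma}\label{desc}
Let $P=MU$ be a standard parabolic subgroup of $H$.
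\begin{enumerate}
\item[(a)] Let $\Theta_M$ be a stable virtual character of $M(F)$. Then $i_P\Theta_M$ is stable. Its lift is $i_{\tP}(\Theta_M^E)$ if $P$ is relevant, and is zero otherwise.
\item[(b)] Let $\Theta$ be a stable virtual character of $H(F)$. Then $\Theta^E$ is a virtual character and $r_P\Theta$ is stable. If $P$ is relevant, then $r_{\tP}(\Theta^E)=(r_P\Theta)^E$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the formulas of van Dijk and Casselman, and their twisted forms \cite{Le}. Let $\delta\in\tG(F)$ and $\gamma\in H(F)$ have the same strongly regular image $a\in\fc(F)$. The value at $\gamma$ of a character induced from $P$ is a sum over the rational parabolic subgroups of type $P$ containing $\gamma$. The value at $\delta$ of a character induced from $\tP$ is a sum over the rational parabolic subgroups of type $\Res_{E/F}P_E$ normalized by $\delta$. Over $\overline F$, both sets of parabolic subgroups are in Galois-equivariant bijection with the fiber of $\fc_M\to\fc$ over $a$. The Jacobians and modulus characters of corresponding terms agree, because ${\rm Ad}(\delta)$ permutes $r$ copies of ${\rm Lie}\,U$ cyclically and its $r$-th power acts on each as ${\rm Ad}(\gamma)$. This proves (a), as an identity of functions. With (S2) and (S3) it shows that all lifts are virtual characters.

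Now let $\delta\in\tM(F)$ be strongly regular, and let $t$ lie in the split center $A_M(F)$. Then $\cN(t\delta)=t^r\cN\delta$. If $t$ contracts $U$ sufficiently, Casselman's formula says that $r_{\tP}(\Theta^E)(t\delta)$ is $\Theta^E(t\delta)$ divided by the square root of the modulus character. The same holds on $M(F)$. Thus $r_P\Theta$ takes equal values at $t\gamma$ and $t\gamma'$ when $\gamma,\gamma'$ are stably conjugate in $M(F)$, and the two sides of the formula in (b) agree at $t\delta$. As functions of $t$, all these expressions are finite linear combinations of characters of $A_M(F)$. So the identities hold for $t=1$ too.
\end{proof}

\subsection{Proof of Corollary \ref{explicit}}

By Theorem \ref{main} it suffices to treat $z=1$. Let $B=TU$ be a Borel subgroup of $G$, and put $T_1=T(E)\cap I_E$ and $T^+=T(F)\cap I^+$. The natural maps
$$
\Pi^{I_E}\to(\Pi_U)^{T_1},\qquad \pi^{I^+}\to(\pi_U)^{T^+}
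$$
are bijective for admissible representations of $G(E)$ and $G(F)$ respectively \cite{MP}. The first commutes with $\theta$, and the second with the parahoric subgroup of $T(F)$. So Lemma \ref{desc}(b) gives, for stable $\Theta$,
$$
\Theta^E(e_{I_E})=(r_B\Theta)^E(e_{T_1})=(r_B\Theta)(e_{T_N}).
$$
This holds for any $E/F$. If $E/F$ is tame, then $T^+\subset T_N$. Indeed, the norm is surjective on the parahoric subgroups of tori in an unramified extension, and in a totally ramified extension of degree $e$ prime to $p$ its image contains all $e$-th powers. The right side above is then $\Theta(e_{T_NI^+})$, and we conclude by (\ref{weyl}) and (S1). \qed

\subsection{The shape of a minimal counterexample}

\begin{prop}\label{minimal}
Suppose that {\rm (BC)} holds for the proper Levi subspaces of $\tG$ and fails for $\tG$. Then:
\begin{enumerate}
\item[(a)] it fails for some stable $\Theta\in\Dell(H)$;
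\item[(b)] $\tG$ has an elliptic triple $(\bM_0,\chi,w)$ in which $\bM_0$ is a minimal Levi subgroup and $\chi$ is a unitary character with $\chi_{\rm sc}$ unramified.
\end{enumerate}
\end{prop}

\begin{proof}
By (S2) and (S4), a stable virtual character with parameter $\lambda$ is a sum of terms $i_P\Theta_M$, where $\Theta_M$ is stable, is elliptic tempered up to a twist, and has a parameter mapping to $\lambda$. If $M\ne H$, then Lemma \ref{desc}(a) and (BC) for $\tM$ show that such a term satisfies (BC). So (BC) fails for a term with $M=H$. Twisting by an unramified character gives (a).

Let $\Theta$ be as in (a), with parameter $\lambda$. Let $(\bM_0,\chi)$ be the cuspidal support of an almost unramified constituent of $\Theta^E$ whose parameter is not $\lambda|_E$. Let $\Xi\ne0$ be the part of $\Theta^E$ with this cuspidal support. By (S3) and (E1), $\Xi\in\Dell(\tG)$. We claim that
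\begin{equation}\label{killed}
r_{\tP}\,\Xi=0\qquad\text{for all }\tP\ne\tG .
\end{equation}
Indeed, $r_{\tP}\Xi$ is the part of $r_{\tP}(\Theta^E)=(r_P\Theta)^E$ whose cuspidal supports map to $(\bM_0,\chi)$, and its constituents are almost unramified. By (S4), $r_P\Theta$ is a sum of stable virtual characters with parameters mapping to $\lambda$. By (BC) for $\tM$, a constituent of $r_{\tP}\Xi$ would have a parameter mapping to $\lambda|_E$, contrary to the choice of $\chi$.

Let $\Pi$ be a constituent of $\Xi$ and let $\widehat\Pi$ be its Aubert dual, which is irreducible. Let $\bP_0$ be a minimal parabolic subgroup. By \cite{Au} there is a functorial exact sequence
$$
0\to\Pi\to\bigoplus_{\bP\text{ maximal}}i_{\bP}r_{\bP}\Pi\to\cdots\to i_{\bP_0}r_{\bP_0}\Pi\to\widehat\Pi\to0,
$$
in which the sums are over standard parabolic subgroups. By functoriality $\tG(F)$ acts on the sequence. Summands that it permutes non-trivially do not contribute to the trace. So the twisted characters satisfy
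$$
\pm\Theta_{\widehat\Pi}=\Theta_\Pi+\sum_{\tP\ne\tG}\pm\, i_{\tP}r_{\tP}\Theta_\Pi ,
$$
with signs independent of $\Pi$. Write $\Xi=\sum c_\Pi\Theta_\Pi$. Then (\ref{killed}) gives $\sum c_\Pi\Theta_{\widehat\Pi}=\pm\Xi$. Hence $\widehat\Pi$ is also a constituent of $\Xi$, and both $\Pi$ and $\widehat\Pi$ are tempered.

The exponents of $r_{\bP_0}\widehat\Pi$ are the transforms of those of $r_{\bP_0}\Pi$ by the longest Weyl element \cite[Thm.~1.7]{Au}. By Casselman's criterion, the real parts of the latter exponents lie both in the closed cone spanned by the positive roots and in its negative. So they vanish, and $\chi$ is unitary. Finally, $\Xi$ involves an elliptic triple $(\bM,\sigma,w)$ with cuspidal support $(\bM_0,\chi)$. A discrete series representation with unitary cuspidal support is supercuspidal, again by Casselman's criterion. Hence we may take $(\bM,\sigma)=(\bM_0,\chi)$.
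\end{proof}

\subsection{Elliptic triples in the principal series}

Let $\Sigma$ be the reduced root system of the affine Weyl group of $\bG_{\rm sc}(F)$. Its coroot lattice $Q^\vee\subset V=\mathfrak a_{\bM_0}^{\bG}$ is the group of translations, so an unramified $\chi_{\rm sc}$ is a character of $Q^\vee$. For $\alpha\in\Sigma$, let $q_{\alpha,0}$ and $q_{\alpha,1}$ be the Hecke parameters of two adjacent walls with direction $\alpha$. Plancherel factors do not change on pulling back to $\bG_{\rm sc}$. So the formula for the $c$-function \cite[\S3]{Cas} shows that, for unitary $\chi$,
\begin{equation}\label{mu}
\mu_\alpha(\chi)=0\iff
\begin{cases}
\chi_{\rm sc}(\alpha^\vee)=1,\quad\text{or}\\
\chi_{\rm sc}(\alpha^\vee)=-1\ \text{ and }\ q_{\alpha,0}\ne q_{\alpha,1}.
\end{cases}
\end{equation}

\begin{prop}\label{classif}
Suppose that $\tG$ has a triple $(\bM_0,\chi,w)$ as in Proposition \ref{minimal}(b). Then every $F$-simple factor of $\bG_{\rm ad}$ is a restriction of scalars of one of the following groups:
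\begin{enumerate}
\item[(1)] an inner form of ${\rm PGL}_n$;
\item[(2)] a ramified ${\rm PU}_3$;
\item[(3)] the non-quasi-split inner form of the unramified ${\rm PU}_4$.
\end{enumerate}
If $\alpha$ is a root of a factor of relative rank one, then $\chi_{\rm sc}(\alpha^\vee)=-1$.
\end{prop}

\begin{proof}
Write $\chi_{\rm sc}=e^{2\pi i\langle x,\cdot\rangle}$ with $x\in V^*$. By (\ref{mu}), $x$ lies on none of the hyperplanes $\langle\cdot,\alpha^\vee\rangle\in\mathbb Z$. So it lies in an open alcove $C$ of this arrangement. The element $w$ preserves $\Sigma$ and fixes $\chi_{\rm sc}$. Hence $x-wx$ lies in the lattice dual to $Q^\vee$, and the affine map $\tilde w(y)=wy+x-wx$ preserves the arrangement. It fixes $x$, so it preserves $C$. By ellipticity, $x$ is its only fixed point.

The alcove $C$ is a product of simplices, one for each irreducible component of $\Sigma$. The stabilizer of a given simplex in $\langle\tilde w\rangle$ has exactly one fixed point in that simplex. Since it fixes the barycenter of each orbit of vertices, it is transitive on the vertices, and the component of $x$ is the barycenter of the simplex. An irreducible affine diagram which is not of type $\widetilde A$ is a tree with at least three vertices, and has no vertex-transitive group of automorphisms. So every component of $\Sigma$ has type $A$. On a component of type $A_1$ the barycenter gives $\chi_{\rm sc}(\alpha^\vee)=-1$, and (\ref{mu}) forces $q_{\alpha,0}=q_{\alpha,1}$.

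Now we consult the tables of \cite{Ti}. Anisotropic groups, and groups of relative type $A_m$ with $m\ge2$, are inner forms of ${\rm PGL}_n$. The absolutely simple groups of relative rank one have parameters $(q^{d_0},q^{d_1})$ with the following exponents.
$$
\begin{array}{c|c|c|c|c|c|c|c}
{}^dA_{2d-1}&C\text{-}BC_1&{}^2A_3''&{}^2A_2'&{}^2C_2,\ {}^2C\text{-}B_2&{}^2C_3,\ {}^2C\text{-}B_3&{}^4D_4&{}^4D_5\\ \hline
d,d&1,1&3,3&3,1&2,1&2,3&4,1&4,3
\end{array}
$$
The exponents are equal only in the first three columns, which are the cases (1), (2) and (3).
\end{proof}

\section{Various reductions}\label{reductions}

Let $\GU_n$ denote the quasi-split unitary similitude group of a quadratic extension. Like $\GL_n$, it has a simply connected derived group, and its center is an induced torus.

\begin{prop}\label{reduce}
Suppose that each $H_i$ is ${\rm PGL}_n$ or ${\rm PU}_n$, and let $H_i'$ be the corresponding $F_i$-group $\GL_n$ or $\GU_n$. There are base change spaces $\tG_{ij}$ for $H'_i$, relative to $E_i/F_i$, with the following properties. Their adjoint groups are the simple factors of $\bG_i$, up to restriction of scalars. If they all satisfy {\rm (BC)}, then so does $\tG$.
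\end{prop}

\begin{proof}
Put $H'=\prod_i\Res_{F_i/F}H_i'$, with center $Z'$, and put $\bZ'=\Res_{E/F}Z'_E$. Define
$$
H^{(1)}=H\times_{H_{\rm ad}}H',\qquad H^{(2)}=H'\times\big(H^{(1)}/H^{(1)}_{\rm der}\big).
$$
Then $H^{(1)}\to H$ is surjective with kernel $Z'$. Since $H'_{\rm der}$ is simply connected, $H^{(1)}\to H^{(2)}$ is injective and is an isomorphism on derived groups.

\smallskip

\emph{Step 1: passage from $H$ to $H^{(1)}$.} Lift the cocycle $\xi$ to a cochain with values in $\bH^{(1)}/Z(H^{(1)})$. Its coboundary $y$ takes values in $\bZ'/Z'$. Lift a point of $\tG(F)$ to $\delta\in\bH^{(1)}(\overline F)\theta$. The Galois action twisted by the cochain multiplies $\delta$ by a $1$-cochain in $\bZ'$, whose coboundary is $(1-\theta)y$. The sequence
$$
1\to\bZ'/Z'\xrightarrow{\,1-\theta\,}\bZ'\xrightarrow{\,N\,}Z'\to1
$$
is exact and $H^1(F,Z')=0$, so $1-\theta$ is injective on $H^2$. Hence $y$ is a coboundary and $\xi$ lifts to a cocycle. We obtain a space $\tG^{(1)}$ which is a $\bZ'$-torsor over $\tG$. The maps $\tG^{(1)}\to\tG$, $\bG^{(1)}\to\bG$ and $H^{(1)}\to H$ are surjective on $F$-points, and they commute with $\cN$.

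Pull back a stable $\Theta$ with parameter $\lambda$, and an almost unramified constituent $\Pi$ of $\Theta^E$. If $\tG^{(1)}$ satisfies (BC), then $\lambda_\Pi$ and $\lambda|_E$ are conjugate under some $g\in\widehat H^{(1)}$. The image of $g$ in $\widehat{Z'}$ is $W_E$-invariant. The group $\widehat{Z'}{}^{W_E}$ is connected, so it is the image of $Z(\widehat H^{(1)})^{W_E}$. Thus we may take $g\in\widehat H$, and $\tG$ satisfies (BC).

\smallskip

\emph{Step 2: passage from $H^{(1)}$ to $H^{(2)}$.} Pushing the cocycle forward gives $\tG^{(1)}\subset\tG^{(2)}$. Let $\Theta$ be stable on $H^{(1)}(F)$, with parameter $\lambda$. We may assume that it has a central character. Extend this character to $Z(H^{(2)})(F)$, and so extend $\Theta$ to the group $Z(H^{(2)})(F)H^{(1)}(F)$. This group is open and normal of finite index in $H^{(2)}(F)$, and is a union of stable classes. As $\Theta$ is invariant under $H^{(2)}(F)$, its extension by zero $\Theta_2$ is a multiple of an induced virtual character. It is stable, and its constituents have parameters mapping to $\lambda$.

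Now $\Theta^E$ is the restriction of $\Theta_2^E$. So an almost unramified constituent $\Pi$ of $\Theta^E$ occurs in the restriction of a constituent of $\Theta_2^E$, which is again almost unramified. If $\tG^{(2)}$ satisfies (BC), then (S4) gives $\lambda_\Pi=\lambda|_E$.

\smallskip

\emph{Step 3: products and tori.} The space $\tG^{(2)}$ is a product of spaces for the groups $\Res_{F_i/F}H_i'$ and for a torus. Stable virtual characters of a product are spanned by tensor products of stable ones, so (BC) may be checked on the factors. For a torus, the lift of a character $\eta$ has the single constituent $\eta\circ N_{E/F}$, whose parameter is $\lambda_\eta|_E$.

\smallskip

\emph{Step 4: restriction of scalars.} Consider the factor belonging to $\Res_{F_i/F}H_i'$. The algebra $E\otimes_FF_i$ is a product of $s$ copies of $E_i$, permuted cyclically by $\theta$. By Shapiro's lemma, the cocycle determines for each $j=1,\dots,s$ a space $\tG_{ij}$ for $H'_i$, relative to $E_i/F_i$ and $\theta^s$. Sending $\delta$ to the $j$-th component of $\delta^s$ is a surjection onto $\tG_{ij}(F_i)$ which commutes with $\cN$. The twisted character of $\Pi_1\otimes\cdots\otimes\Pi_s$ is the pull-back of a twisted character of $\Pi_j$. So if this tensor product is a constituent of $\Theta^E$, then each $\Pi_j$ is a constituent of the lift of $\Theta$ to $\tG_{ij}$. By Mackey's formula, restricting a parameter of $\Res_{F_i/F}H_i'$ to $W_E$ amounts to restricting the corresponding parameter of $H'_i$ to each of the $s$ copies of $W_{E_i}$. Hence (BC) for the $\tG_{ij}$ implies (BC) for this factor.
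\end{proof}

\section{The global trace formula}\label{global}

In this section $\tG$ is a base change space for one of the following groups, where $K/F$ is the extension defining $\GU_n$:
\begin{enumerate}
\item[(I)] $H=\GL_n$, in which case we put $K=F$;
\item[(II)] $H=\GU_n$, with $K\subset E$;
\item[(III)] $H=\GU_3$, with $K\not\subset E$.
\end{enumerate}

\begin{prop}\label{typeA}
If $\Theta\in\Dell(H)$ is stable with parameter $\lambda$, then $\Theta^E$ has parameter $\lambda|_E$.
\end{prop}

In each case $H_{\rm der}$ is simply connected, and $D=H/H_{\rm der}$ becomes an induced torus over $E$. Hence $H^1(F,\bG)=1$. For strongly regular $a$, the homogeneous space $\cN^{-1}(a)$ defines a class $o(a)\in H^2(F,T_a)$, which vanishes if and only if some $\bG$-torsor maps to $\cN^{-1}(a)$. Therefore:

\smallskip

$(*)$ \emph{$\cN^{-1}(a)$ has a rational point if and only if $o(a)=0$. Its rational conjugacy classes then form a torsor under $H^1(F,T_a)$.}

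\subsection{An orthogonality lemma}

\begin{lemma}\label{orth}
Let $\Theta_1,\Theta_2$ be stable virtual characters of $H(F)$ whose constituents have unitary central characters. If $\langle\Theta_1^E,\Theta_2^E\rangle\ne0$, then they have constituents $\pi_1,\pi_2$ with $\lambda_{\pi_1}|_E=\lambda_{\pi_2}|_E$.
\end{lemma}

\begin{proof}
Let $a$ be elliptic. The torus $T_a\cap H_{\rm der}$ is anisotropic, so its $H^2$ vanishes. Hence $H^1(F,T_a)\to H^1(F,D)$ is surjective and $H^2(F,T_a)\to H^2(F,D)$ is injective. The image of $o(a)$ is the analogous class for the norm map $\tG/\bG_{\rm der}\to D$. By $(*)$, $a$ is a norm if and only if its image in $D(F)$ lies in the image of that map on $F$-points, which is a coset of $N_{E/F}D(E)$. The characteristic function of this coset has the form $\sum_\eta c_\eta\eta$, where $\eta$ runs over the characters of $D(F)/N_{E/F}D(E)$.

If $a$ is a norm, there are $|H^1(F,T_a)|$ classes above it in $\tG(F)$, and $|H^1(F,T_a)|/|H^1(F,D)|$ classes above it in $H(F)$. The ratio does not depend on $a$. Writing both inner products as integrals over $\fc(F)$, we obtain
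$$
\langle\Theta_1^E,\Theta_2^E\rangle=C\sum_\eta c_\eta\langle\eta\Theta_1,\Theta_2\rangle
$$
for a constant $C$. The parameter of each $\eta$ is trivial on $W_E$. The lemma now follows from (E2).
\end{proof}

\subsection{The global set-up}

Let $\Theta$ be as in Proposition \ref{typeA}. Suppose that $\lambda'$ is the parameter of a constituent of $\Theta^E$, and let $\Xi$ be the part of $\Theta^E$ with parameter $\lambda'$. By (S3) and (E1)--(E3), $\Xi$ lies in $\Dell(\tG)$, and $\Theta^E(\phi_\Xi)=\langle\Xi,\Xi\rangle\ne0$. So $\phi_\Xi$ has a non-zero stable orbital integral at some elliptic point. In particular, elliptic norms exist.

Choose a Galois extension of number fields which has $KE/F$ as a completion and has the same Galois group. Let $m$ be an even multiple of the order of the class of $\xi$ in the finite abelian group $H^1(F,\bH/Z)$. Extend the base field by a totally imaginary extension of degree $m$ in which the chosen place splits completely. We obtain a Galois extension $\un L/\un F$ with $\un F$ totally imaginary, and $m$ places of $\un F$ at each of which it is $KE/F$. Let $v$ and $v'$ be two of them. Let $\un E,\un K\subset\un L$ correspond to $E,K$, and let $\un H$ be the group $\GL_n$ or $\GU_n$ over $\un F$ defined by $\un K$. Write $\A$ for the adeles of $\un F$ and $\Gamma$ for its Galois group.

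By \cite[Prop.~2.6]{Ko86a} there is a global cocycle whose class is $\xi$ at these $m$ places and is trivial elsewhere. It defines $\un\bG$ and $\un\tG$. The derived group of $\un\bG$ is simply connected and the quotient is an induced torus. So $\un\bG$ has weak approximation, and it has trivial $H^1$ over $\un F$ and over all its completions. In particular $\un\tG(\un F)\ne\emptyset$, and $(*)$ holds globally and at each place.

Fix a finite place $u$ which splits completely in $\un L$ and is not one of the $m$ places. We consider products $\un\phi=\otimes\phi_w$ and $\un f=\otimes f_w$ of associated functions, subject to the following conditions.

\smallskip

(a) At $v'$, both functions are supported on elliptic strongly regular elements. Their orbital integrals depend only on the image in $\fc$, and their stable orbital integrals equal the characteristic function of a small compact open set $\Omega$ of elliptic norms.

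(b) At $u$, we have $\phi_u=g\otimes\cdots\otimes g$ and $f_u=g*\cdots*g=g$, where $g\neq0$ is an idempotent in a supercuspidal Bernstein component of the Hecke algebra of $\un H(\un F_u)$.

(c) At an archimedean place, $\phi_w$ is a tensor product of $r$ functions and $f_w$ is their convolution.

(d) Outside a large finite set $S$ of places, $\phi_w$ is spherical and $f_w$ is its spherical base change. These are associated by \cite{Ko86b,Cl,Lab90}.

\subsection{Comparison of trace formulas}

By (a) and (b), the simple trace formula of Deligne and Kazhdan and its twisted form apply; see \cite[Ch.~1, \S2]{AC} and \cite[\S4]{Lab99}. The traces of $\un\phi$ and $\un f$ on the spaces of cusp forms are thus the sums of their elliptic strongly regular terms. As usual we divide by the connected split center at infinity, which affects only the constants.

\begin{lemma}\label{stab}
Each of the two traces is a non-zero constant multiple of $\sum_a\prod_w\SO_a(\phi_w)$, where $a$ runs over the strongly regular points of $\fc(\un F)$.
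\end{lemma}

\begin{proof}
Only points $a\in\Omega$ contribute. For these, $T=T_a$ has the same split rank over $\un F$ and over $\un F_{v'}$, since $v'$ is inert in $\un L$. So the surjection $X_*(T)_{\Gamma_{v'}}\to X_*(T)_\Gamma$ has finite kernel. It follows that $H^1(\un F_{v'},T)$ maps onto the torsion subgroup $\mathcal A$ of $X_*(T)_\Gamma$. Consider the Tate--Nakayama sequence
$$
H^1(\un F,T)\to\bigoplus_wH^1(\un F_w,T)\to\mathcal A\to H^2(\un F,T)\to\bigoplus_wH^2(\un F_w,T).
$$
Its last map is injective. By $(*)$, $a$ is a global norm if and only if it is a norm at every place. If it is not, it contributes to neither expression.

If it is, the rational classes above $a$ map to the adelic classes with fibers of size $|\ker^1(\un F,T)|$, and the image is a fiber of the map to $\mathcal A$. The orbital integrals of $\phi_{v'}$ are constant on a torsor under $H^1(\un F_{v'},T)$, and this group maps onto $\mathcal A$. So, with Tamagawa measures, $a$ contributes a constant times
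$$
\tau(T)\,\frac{|\ker^1(\un F,T)|}{|\mathcal A|}\prod_w\SO_a(\phi_w).
$$
The coefficient in front of the product is $1$, by Ono's formula.

On $\un H$, the pre-stabilization of \cite[\S9]{Ko86a} gives $\tau(\un H)\sum_a\sum_\kappa{\rm O}^\kappa_a(\un f)$. Since $v'$ is inert in $\un L$, the index $\kappa$ runs over $\widehat T^\Gamma/Z(\widehat H)^\Gamma$, and this group injects into $\widehat T^{\Gamma_{v'}}/Z(\widehat H)^{\Gamma_{v'}}$. By (a), only $\kappa=1$ contributes.
\end{proof}

We can make the sum non-zero with $\phi_v=\phi_\Xi$. By weak approximation, choose $\delta\in\un\tG(\un F)$ such that $a=\cN\delta$ is elliptic at $v'$, and such that $\SO_a(\phi_\Xi)$ and $\SO_a(\phi_u)$ are non-zero. At the other places choose non-negative functions which are positive at $\delta$, almost all of them units. Only finitely many rational points of $\fc$ contribute, so we may shrink $\Omega$ around $a$ until $a$ is the only one.

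Now let the functions outside $S$ vary, and use the linear independence of the characters of the spherical Hecke algebra. For each family $c$ of Satake parameters of $\un\bG$ outside $S$ we get an identity
\begin{equation}\label{sep}
\Xi_c(\phi_v)=\Theta_c(f_v),
\end{equation}
valid for all associated $\phi_v,f_v$, the remaining components being those just chosen. Here $\Xi_c$ is an absolutely convergent combination of the twisted characters of the components $\Pi_v$, for cuspidal $\Pi$ with Satake parameters $c$. Likewise $\Theta_c$ is a combination of the characters of the $\pi_v$, for cuspidal $\pi$ whose Satake parameters restrict to $c$. All these $\Pi$ and $\pi$ are supercuspidal at $u$. We fix $c$ such that $\Xi_c(\phi_\Xi)\ne0$.

\subsection{Local-global compatibility}

\begin{lemma}\label{lg}
The parameters $\lambda_{\Pi_v}$ and $\lambda_{\pi_v}|_E$, for all $\Pi$ and $\pi$ occurring in {\rm (\ref{sep})}, coincide. Only finitely many $\Pi_v$ and $\pi_v$ occur.
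\end{lemma}

\begin{proof}
In cases (II) and (III), the surjection ${\rm U}_n\times Z\to H$ has kernel ${\rm U}_1$, and gives an embedding $\widehat H\subset\GL_n(\mathbb C)\times\widehat Z$. To each $\Pi$ and each $\pi$ we attach a cuspidal representation of $\GL_n(\A_{\un L})$. In cases (II) and (III) we also attach Hecke characters of $\un L$, obtained from the central character. At each finite place, their semi-simplified parameters will be the restrictions of the Fargues--Scholze parameter of $\Pi$ or $\pi$.

For an inner form of $\GL_n$, we use the global Jacquet--Langlands correspondence \cite{Ba}. The required local compatibility follows from it and from \cite[Thm.~1.0.3]{HKW}. For a unitary similitude group, which is quasi-split in every case that occurs, we choose a cuspidal constituent of the restriction to ${\rm U}_n$. By \cite[Thm.~2.5.2]{Mok} it has a global parameter, and its local components lie in the corresponding local packets. This parameter is a cuspidal representation of $\GL_n$, because of the place $u$. By \cite[Thm.~II]{DHKZ}, the Fargues--Scholze correspondence for ${\rm U}_n$ is the semi-simplification of Mok's. Finally, for $\pi$ we pass from $\un K$ to its cyclic extension $\un L$ by base change \cite{AC}. This is compatible with restriction of local parameters at every place, and it preserves cuspidality because $u$ splits.

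By strong multiplicity one, the data attached to all the $\Pi$ and $\pi$ are the same. So the parameters in the lemma have the same restriction to $W_{KE}$. In cases (I) and (II) we have $KE=E$, and the first assertion follows.

In case (III), parameters of $W_E$ for ${\rm U}_3$ and for $Z$ are determined by their restrictions to $W_{KE}$; see \cite[Thm.~8.1]{GGP}. Suppose that $g\in\GL_3(\mathbb C)\times\widehat Z$ conjugates one parameter for $H$ into another. Its image in $\widehat{\rm U}_1$ is Galois invariant, hence is $\pm1$. Multiplying $g$ by the invariant central element $-1\in\GL_3(\mathbb C)$ if necessary, we get $g\in\widehat H$. So the first assertion holds here too.

Only finitely many semi-simple parameters have a given restriction to $W_{KE}$. For the groups at hand, the comparisons just quoted show that each of them belongs to finitely many representations. This gives the second assertion.
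\end{proof}

\subsection{Proof of Proposition \ref{typeA}}

By Lemma \ref{lg}, $\Xi_c$ and $\Theta_c$ are virtual characters. Taking $\phi_v=0$ in (\ref{sep}) shows that $\Theta_c$ is stable. Then (\ref{weyl}) and (S1) give $\Xi_c=\Theta_c^E$.

Since $\Xi_c(\phi_\Xi)\neq0$, property (E3) provides a unitary unramified character $\eta$ of $H(F)$ with $\langle\Xi_c,(\eta\circ\cN)\Xi\rangle\ne0$. Replace $\Theta$ by $\eta\Theta$. This twists $\lambda|_E$ and $\lambda'$ in the same way, so we may assume that $\eta=1$. By (E2) and Lemma \ref{lg}, $\Xi_c$ has parameter $\lambda'$, and all the constituents of $\Theta_c$ have parameters restricting to $\lambda'$. By (E2) again,
$$
\langle\Theta_c^E,\Theta^E\rangle=\langle\Xi_c,\Xi\rangle\ne0 .
$$
Lemma \ref{orth} now gives $\lambda'=\lambda|_E$. \qed

\section{Proof of the theorem}\label{final}

Suppose that Theorem \ref{spectral} is false. Among the admissible counterexamples, over all cyclic extensions $E/F$, choose one for which the absolute semi-simple rank of $H$ is least. By Lemma \ref{parity}, Proposition \ref{minimal} applies to it. By Proposition \ref{classif}, every $H_i$ is ${\rm PGL}_n$ or ${\rm PU}_n$. By Proposition \ref{reduce}, one of the spaces $\tG_{ij}$ is a counterexample. It is admissible and its rank is no larger, so it is again minimal. We rename it $\tG$, and we rename its fields $E/F$.

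If the adjoint group is of type (1) in Proposition \ref{classif}, then we are in case (I) or (II) of section \ref{global}. If it is of type (2), we are in case (III). In these cases Proposition \ref{minimal}(a) contradicts Proposition \ref{typeA}.

There remains type (3). Here $H=\GU_4$, the extension $KE/E$ is unramified quadratic, and $\bG$ is not quasi-split. By admissibility, $r$ is odd. Let $(\bM_0,\chi,w)$ be a triple as in Proposition \ref{minimal}(b). The space $\mathfrak a_{\bM_0}^{\bG}$ is a line, on which $w$ acts by $-1$. Hence $w^r$, which is represented in $\bG(F)$, is the non-trivial element $s$ of the Weyl group. Since $w$ fixes $\chi$, we have $s\chi=\chi$.

The group $\bG(F)$ is the similitude group of the sum of a hyperbolic plane and an anisotropic hermitian plane $V_0$ over $KE$. Writing $\nu$ for the multiplier, we have
$$
\bM_0(F)=\{\,{\rm diag}(t,\,g,\,\nu(g)\bar t^{-1})\ :\ t\in(KE)^\times,\ g\in\GU(V_0)\,\},
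$$
and $s$ exchanges the two outer entries. Let $\varpi$ be a uniformizer of $E$, hence also of $KE$. Scaling $V_0$ by $\varpi$ does not change its discriminant, so there is a $g$ with $\nu(g)=\varpi$. For $m={\rm diag}(1,g,\varpi)$ we get
$$
m\,s(m)^{-1}={\rm diag}(\varpi^{-1},1,\varpi).
$$
This element lies in $\bG_{\rm sc}(F)$ and generates the translation lattice $Q^\vee=\mathbb Z\alpha^\vee$. So $s\chi=\chi$ gives $\chi_{\rm sc}(\alpha^\vee)=1$, whereas Proposition \ref{classif} gives $\chi_{\rm sc}(\alpha^\vee)=-1$.

This contradiction proves Theorem \ref{spectral}. Theorem \ref{main} and its corollaries follow. \qed

\end{document}
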